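\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\fs}{\mathfrak{s}}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}

\title{Large Framings and Homology Spheres}
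\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact orientable smooth 4-manifold $X$ with $b_1(X)=0$, we find infinitely many hyperbolic homology 3-spheres that embed smoothly in a homology 4-sphere but not in $X$. The obstruction comes from instantons of small energy. Along the way we construct finitely presented perfect groups of arbitrarily large weight.
\end{abstract}

\maketitle

\section{Introduction}

Every closed orientable 3-manifold embeds smoothly in some connected sum of copies of $S^2\times S^2$, but it is hard to decide which ones embed in a given 4-manifold. For $S^4$ this is Problem 3.20 on Kirby's list \cite{Kirby}. Kawauchi \cite{Kawauchi} showed that no compact oriented 4-manifold contains all closed 3-manifolds, and Aceto, Golla and Larson \cite{AGL} found homology spheres that need arbitrarily many copies of $S^2\times S^2$. Further bounds follow from the inequality for Fr\o yshov's invariant $q_3$ \cite{Froyshov} proved by Daemi, Liu and Miller Eismeier \cite{DLM}. None of these bounds says anything about a homology sphere that bounds a homology ball, and hence embeds in a homology 4-sphere.

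Budney and Burton \cite[Question 8.3]{BB} asked whether a 3-manifold can embed in a homology 4-sphere without embedding in $S^4$. McDonald \cite{McD} found infinitely many homology spheres that embed in a homology 4-sphere but in no homotopy 4-sphere. He later showed that his examples do embed in $S^2\times S^2$ \cite{McD2}. His obstruction rests on a theorem of Taubes \cite{Taubes}, which needs a definite intersection form, as do the related results of Daemi \cite{Daemi} and Taniguchi \cite{Taniguchi}. To our knowledge, the following has been open even for $n=1$.

\begin{Ques}
Is there an $n$ such that every homology 3-sphere that embeds in a homology 4-sphere also embeds in $\#^n(S^2\times S^2)$?
\end{Ques}

We show that there is not, and we allow any intersection form and any fundamental group. The \textbf{weight} $\wt(\Gamma)$ of a group $\Gamma$ is the least number of elements that normally generate it. Manifolds and embeddings are smooth, and homology spheres are taken over $\Z$.

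\begin{Thm}\label{mainthm}
Let $n\geq 0$ and let $\Sigma$ be a homology 3-sphere. There are infinitely many hyperbolic homology 3-spheres $Y$, homology cobordant to $\Sigma$, such that every closed connected orientable 4-manifold $X$ containing $Y$ as a separating submanifold satisfies
\[ b_2(X)>n \qquad\text{or}\qquad \wt(\pi_1(X))>n. \]
If $\Sigma=S^3$, then each of these $Y$ embeds in a homology 4-sphere.
\end{Thm}

The case $n=0$, $\Sigma=S^3$ contains McDonald's theorem. Neither alternative can be dropped, since for $\Sigma=S^3$ the manifolds $Y$ embed both in a manifold with $b_2=0$ and in a simply connected one. Smoothness is also needed, since every homology sphere has a locally flat embedding in $S^4$ \cite{Freedman}. Separation is automatic when $b_1(X)=0$, which gives the following.

\begin{Cor}\label{cor:fixed}
For every compact orientable 4-manifold $X$ with $b_1(X)=0$, there are infinitely many hyperbolic homology 3-spheres that embed in a homology 4-sphere but not in $X$.
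\end{Cor}

We do not know whether nonseparating embeddings can be excluded too when $b_1(X)>0$.

Taubes proved that if $P$ is the Poincar\'e sphere, then $P\#\overline P$ bounds no simply connected definite manifold \cite[Proposition 1.7]{Taubes}. We obtain an indefinite version of this.

\begin{Thm}\label{thm:indef}
For every $n$ there is a homology 3-sphere $Y$ such that every compact simply connected 4-manifold with boundary $Y\#\overline Y$ has $b^+>n$ and $b^->n$.
\end{Thm}

A problem in group theory stands in the way of these results. If $Y$ bounds a homology ball whose fundamental group has weight $w$, then surgering $w$ loops and doubling puts $Y$ in a simply connected manifold with $b_2=4w$. So we need finitely presented perfect groups of large weight. Whether a finitely generated perfect group can have weight greater than one was Wiegold's problem, which Chen and Lodha \cite{CL} solved only recently. We know of no earlier examples with weight proved to be greater than two.

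\begin{Thm}\label{thm:weight}
For every $n$ there is a perfect group of weight greater than $n$ that has a finite presentation with equally many generators and relators.
\end{Thm}

The paper is arranged in three further sections.

Section 2 contains the obstruction. We show that if the 2-handles of an acyclic handlebody have large enough framings, then many $\SU(2)$ representations of its fundamental group extend over any closed 4-manifold with $H_1=0$ and small $b^+$ that contains it.

Section 3 constructs the groups and representations to which the obstruction applies, and proves Theorem \ref{thm:weight}. It uses no gauge theory.

Section 4 makes the boundaries of the handlebodies hyperbolic and deduces the remaining results.

\section{The Gauge Theoretic Input}

We identify $\SU(2)$ with the unit quaternions and $\su(2)$ with the imaginary quaternions, and use the Euclidean norm on both. The group $G=\SO(3)$ acts on both by conjugation. A finite presentation is \textbf{balanced} if it has equally many generators and relators.

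\begin{Def}
A \textbf{family} of representations of a finitely presented group $\Gamma$ consists of a principal $G$-bundle $K\to Z$ over a closed manifold and a $G$-equivariant map $k\mapsto\rho_k$ from $K$ to $\Hom(\Gamma,\SU(2))$, with $\rho_k(\gamma)$ smooth in $k$ for each $\gamma$. We write $\E=K\times_G\su(2)$ and $w_3=w_3(\E)\in H^3(Z;\F_2)$. The family has \textbf{height at least $q$} if $w_3^q\neq0$ and no $\rho_k$ is trivial.
\end{Def}

\begin{Thm}\label{thm:ext}
Let $\Gamma=\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$ be a perfect group with a family of representations. There is an oriented 4-dimensional handlebody $C$, with one 0-handle, $g$ 1-handles and $g$ 2-handles realizing this presentation, that has the following property.

Let $V_1,\dots,V_l$ be closed connected oriented 4-manifolds with $H_1(V_m;\Z)=0$, each with an orientation-preserving embedding of $C$. Let $\Pi$ be the pushout of the maps $\Gamma\to\pi_1(V_m)$, let $b=\sum_m b^+(V_m)$, and let $\pi_1,\dots,\pi_n\in\Pi$. If $w_3^{\,b+n}\neq0$, then some $\rho_k$ extends to a homomorphism $\Pi\to\SU(2)$ sending each of these $n$ elements to $\pm1$.
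\end{Thm}

The handlebody $C$ is a homology ball, since the presentation is balanced and $\Gamma$ is perfect. We will use the theorem in the following form.

\begin{Cor}\label{cor:ineq}
If the family has height at least $q$, then $\wt(\Pi)+\sum_m b^+(V_m)>q$.
\end{Cor}

\begin{proof}
Otherwise, apply Theorem \ref{thm:ext} to a minimal normal generating set of $\Pi$. The resulting homomorphism has image in $\{\pm1\}$. Since $\Gamma$ is perfect, $\rho_k$ is then trivial, a contradiction.
\end{proof}

The proof of Theorem \ref{thm:ext} deforms the trivial connection through solutions of a perturbed anti-self-duality equation with prescribed holonomy. Large framings force these solutions to have small energy, and to be flat whenever the prescribed holonomy satisfies the relators. The perturbation is in the spirit of the holonomy perturbations of Donaldson \cite{Donaldson} and Floer \cite{Floer}. The way self-intersection enters the energy is familiar from Kronheimer and Mrowka's singular connections \cite{KM}. The principle that each unit of $b^+$ costs one factor of $w_3$ also underlies \cite{Froyshov,DLM}. We do not use Floer homology.

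\subsection{Local estimates}

All connections are $\SU(2)$ connections of class $L^6_1$, and so are continuous. We compose loops so that holonomy is multiplicative.

We use two cases of Uhlenbeck's gauge fixing theorem on the Euclidean unit 4-ball \cite{Uhlenbeck}, \cite[Chapter 6]{Wehrheim}. If $\|F_A\|_{L^2}$ is below a universal constant, then in some trivialization $A=d+a$ with $a\in L^3_1$, $d^*a=0$ and $\|a\|_{L^2_1}\le c\|F_A\|_{L^2}$. If $\|F_A\|_{L^6}$ is small, then there is a trivialization with $\|a\|_{L^6_1}\le c\|F_A\|_{L^6}$.

For a connection $A$ on an oriented Riemannian 4-manifold $O$ without boundary, put
\[ e_O(A)=\|F_A\|_{L^2(O)}+\|F_A^+\|_{L^6(O)}. \]

\begin{Lem}\label{lem:local}
There is a universal constant $\epsilon_0>0$ for which the following hold. Here $e=e_O(A)$, and the other constants do not depend on $A$.
\begin{enumerate}
\item[(a)] If $O'\subset O$ is compact and $\|F_A\|_{L^2(O)}\le\epsilon_0$, then $\|F_A\|_{L^6(O')}\le c(e+e^2)$.
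\item[(b)] If $B\subset O$ is an embedded closed ball and $e$ is small enough, then in some trivialization over $B$ we have $A=d+a$ with $\|a\|_{C^0(B)}+\|F_A\|_{L^6(B)}\le ce$.
\item[(c)] Fix a set of piecewise smooth loops of bounded length that lie in a compact subset of $O$ and are null-homotopic in $O$. Then $|\hol_\gamma(A)-1|\le ce$ for each loop $\gamma$ in the set.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a), work on a ball so small that its rescaled metric is nearly Euclidean. Rescaling preserves $\|F_A\|_{L^2}$, so a universal $\epsilon_0$ lets us use the first gauge above. There $d^*a=0$ and $d^+a=F_A^+-(a\wedge a)^+$. For a cutoff function $\chi$, the elliptic estimate gives
\[ \|\chi a\|_{L^3_1}\le c\big(\|F_A^+\|_{L^3}+\|a\|_{L^4}\|\chi a\|_{L^{12}}+\|a\|_{L^3}\big). \]
Since $L^3_1\subset L^{12}$ and $\|a\|_{L^4}\le c\epsilon_0$, the middle term can be absorbed once $\epsilon_0$ is below a universal constant. Thus $\|a\|_{L^{12}}\le ce$ on a smaller ball. The interior $L^6$ estimate for the same system bounds $\|a\|_{L^6_1}$, and so $\|F_A\|_{L^6}$, by $c(e+e^2)$ on a still smaller ball. Finitely many such balls cover $O'$.

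Part (b) follows from (a), the second gauge above, and the inclusion $L^6_1\subset C^0$.

For (c) we may assume that $e$ is small, as the left side is at most $2$. Up to retracing arcs, a null-homotopic loop is a product of conjugates of loops contained in coordinate balls. By Arzel\`a--Ascoli, every loop in our set is $C^0$-close to one of finitely many of them. So the balls can be drawn from a fixed finite collection, with uniform bounds on the number and lengths of the small loops. By (b), each small loop has holonomy within $ce$ of $1$. Finally, the function $|x-1|$ on $\SU(2)$ is subadditive and invariant under conjugation.
\end{proof}

\subsection{The handlebody and the equation}

Let $H$ be the 4-dimensional 1-handlebody of genus $g$. Fix an interior base point $p$ and interior loops $\xi_1,\dots,\xi_g$ representing free generators of $\pi_1(H,p)$. Fix a framed link in $\partial H$ whose components represent $r_1,\dots,r_g$, and attach 2-handles along it. We modify this handlebody using two integers $M\geq1$ and $N\geq2$.

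Write the $i$th 2-handle as a tube $[-1,N+1]\times S^1\times D^2$, glued to $H$ along $\{-1\}\times S^1\times D^2$, followed by a cap $D^2\times D^2$. Here $S^1=\R/\Z$, and $u$ denotes the first coordinate. Give the tubes the flat product metric, and extend it over $H$ and the caps independently of $N$. Corners will play no role.

For $1\le j\le N$, let $s$ be the distance from $(j-\frac12,\frac12)$ in the cylinder $[-1,N+1]\times S^1$. Over the disc $\{s\le\frac14\}$, replace the product $D^2$-bundle by a disc bundle $T$ that agrees with it over $\{s\ge\frac1{10}\}$ and has relative Euler number $M$. Fix a metric on $T$ that is the product metric over $\{s\ge\frac1{10}\}$. Make this same replacement for every pair $(i,j)$, and call the result $C$. It is a handlebody with the original attaching link, and with every framing raised by $MN$.

Let $\eta$ be a nonnegative rotation-invariant 2-form on $D^2$ of integral one, supported in the disc of radius $\frac12$. Choose a closed Thom form $\tau$ on $T$, supported in the bundle of discs of radius $\frac12$ and equal to $\eta$ over $\{s\ge\frac1{10}\}$. Our sign convention for the Euler number is that $\int_T\tau\wedge\tau=M$. Let $\phi(s)$ be a nonincreasing function equal to $1$ for $s\le\frac18$ and to $0$ for $s\geq\frac16$, and put $\omega=\phi\tau$. Since $\eta\wedge\eta=0$,
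\begin{equation}\label{eq:omega}
\int_T\omega\wedge\omega=M,\qquad d\omega=d\phi\wedge\eta .
\end{equation}
Fix an embedded closed 4-ball $B$ in the interior of $T$, whose interior contains all points with $s\le\frac16$ and fibre radius at most $\frac12$. We write $T_{ij}$, $B_{ij}$ and $\omega_{ij}$ for the copies in $C$ of the interior of $T$, of $B$, and of $\omega$.

Let $O_{ij}$ be the interior of the part of the $i$th tube where $j-\frac54<u<j+\frac14$ and $s>\frac1{10}$. Let $O_0$ be the interior of what is left of $C$ after deleting the parts $\frac14\le u\le N-\frac14$ of all the tubes. We record the properties of these sets that we need.
\begin{itemize}
\item The isometry types of $O_0$ and $O_{ij}$ do not depend on $M$ or $N$, and no point lies in more than two of these sets.
\item All the forms $\omega_{ij}$ vanish on $O_0$. On $O_{ij}$ only $\omega_{ij}$ is nonzero, and it equals $\phi\eta$, which does not depend on $M$.
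\item The $T_{ij}$ are disjoint, and their common isometry type depends only on $M$.
\end{itemize}

Fix a path in $O_0$ from $p$ to the point $(0,0,0)$ of the $i$th tube. For $0\le j\le N$, let $\gamma_{ij}$ be the loop that follows this path, runs straight to $(j,0,0)$, goes around $\{j\}\times S^1\times\{0\}$, and returns the same way. We choose the path so that $\gamma_{i0}$ is homotopic in $O_0$ to $r_i(\xi_1,\dots,\xi_g)$.

Now let $V$ be a closed connected oriented 4-manifold containing $C$ with its orientation, and extend the metric over $V$ in any way. For a connection $A$ on the trivial bundle over $V$, put
\[ h(A)=\big((\hol_{\xi_i}A)_{i},\ (\hol_{\gamma_{ij}}A)_{i,\,1\le j\le N-1}\big)\in\SU(2)^{gN}. \]
For a point $(x,y)$ of $\SU(2)^{gN}$ indexed in this way, set $y_{i0}=r_i(x)$ and $y_{iN}=1$, and define $\Phi(x,y)\geq 0$ by
\[ \Phi(x,y)^2=\sum_{i=1}^g\sum_{j=1}^N|y_{ij}-y_{i,j-1}|^2 . \]

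Identify $B$ with the unit ball, and choose any path from $p$ to the centre of each $B_{ij}$. Let $\Lambda=\su(2)^{gN}$, where $\su(2)$ is the fibre of the adjoint bundle at $p$. Given $\lambda=(\lambda_{ij})\in\Lambda$, transport $\lambda_{ij}$ with $A$ along the chosen path and then along rays. This gives a continuous section $\lambda_{ij}^A$ over $B_{ij}$ of constant norm $|\lambda_{ij}|$. Our equation for the pair $(A,\lambda)$ is
\begin{equation}\label{eq:main}
F_A^+=\Omega^+,\qquad\text{where}\quad \Omega=\Omega(A,\lambda)=\sum_{i,j}\lambda^A_{ij}\,\omega_{ij}.
\end{equation}
It is invariant under gauge transformations, which act on $\lambda$ through their value at $p$. Parallel transport is given by a convergent series of iterated integrals. So $\Omega$ and $h$ are smooth in $A$ even for the $C^0$ norm, with $\Omega$ taking values in continuous forms. As $L^6_1\subset C^0$ is compact, their derivatives are compact operators on $L^6_1$.

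We measure the size of a pair by the number $E\geq0$ given by
\[ E(A,\lambda)^2=\|F_A-\Omega\|^2_{L^2(V)}+|\lambda|^2,\qquad |\lambda|^2=\sum_{i,j}|\lambda_{ij}|^2. \]
Thus $E=0$ exactly when $\lambda=0$ and $A$ is flat.

\subsection{The energy estimate}

\begin{Prop}\label{prop:energy}
There are $M$ and $\epsilon>0$, independent of $N$ and $V$, such that every solution of \eqref{eq:main} with $E\le\epsilon$ satisfies
\[ E\le4\,\Phi(h(A))\qquad\text{and}\qquad\|F_A\|_{L^2(V)}\le\epsilon_0 . \]
\end{Prop}

\begin{proof}
Constants called $c$ or $c_0$ are independent of $M$, $N$ and $V$. Constants called $c_M$ may depend on $M$, but not on $N$ or $V$. We choose $M$ at the end, and then $\epsilon$.

The form $\Psi=F_A-\Omega$ is anti-self-dual. Write $e_0$, $e_{ij}$ and $e'_{ij}$ for $e_O(A)$ with $O=O_0$, $O_{ij}$ and $T_{ij}$. The properties listed above give
\[ e_0\le\|\Psi\|_{L^2(O_0)},\quad e_{ij}\le\|\Psi\|_{L^2(O_{ij})}+c|\lambda_{ij}|,\quad e'_{ij}\le\|\Psi\|_{L^2(T_{ij})}+c_M|\lambda_{ij}|, \]
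and therefore
\begin{equation}\label{eq:sums}
e_0^2+\sum e_{ij}^2\le cE^2,\qquad \sum (e'_{ij})^2\le c_ME^2 .
\end{equation}
Also $\|F_A\|_{L^2(V)}\le c_ME$, which gives the second assertion for small $\epsilon$.

We first bound some holonomies. Consider the circles $\delta=\{s=s_0\}\times\{z\}$ in $T_{ij}$, where $\frac18\le s_0\le\frac16$ and $|z|\le\frac12$. Let $d_{ij}$ be the supremum of $|\hol_\delta A-1|$ over them. Each $\delta$ is freely homotopic in $O_{ij}$ to the boundary of the square $[j-1,j]\times[0,1]\times\{0\}$. The holonomy around that boundary is conjugate to $\hol_{\gamma_{ij}}A\cdot(\hol_{\gamma_{i,j-1}}A)^{-1}$ or its inverse. By Lemma \ref{lem:local}(c),
\[ d_{ij}\le|\hol_{\gamma_{ij}}A-\hol_{\gamma_{i,j-1}}A|+ce_{ij}. \]
The same lemma, applied in $O_0$, gives
\[ |\hol_{\gamma_{i0}}A-r_i(\hol_{\xi_1}A,\dots,\hol_{\xi_g}A)|\le ce_0,\qquad|\hol_{\gamma_{iN}}A-1|\le ce_0 . \]
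These last errors affect only the $2g$ terms with $j=1$ or $j=N$. Writing $\Phi$ for $\Phi(h(A))$ and using \eqref{eq:sums}, we get
\begin{equation}\label{eq:d}
\Big(\sum d_{ij}^2\Big)^{1/2}\le\Phi+c_0E .
\end{equation}

Next we compare these holonomies with the pairing of $F_A$ and $\Omega$. Fix $(i,j)$ and drop it from the notation. If $\epsilon$ is small in terms of $M$, Lemma \ref{lem:local}(b) gives a trivialization over $B$ with $\|a\|_{C^0}+\|F_A\|_{L^6}\le c_Me'$. In it, $\lambda^A$ differs by at most $c_Me'|\lambda|$ from its value $\mu$ at the centre. Since $F_A=da+a\wedge a$,
\[ \Big|\int\langle F_A\wedge\lambda^A\omega\rangle-\Big\langle\mu,\int da\wedge\omega\Big\rangle\Big|\le c_M|\lambda|(e')^2 . \]
By Stokes' theorem and \eqref{eq:omega}, $\int da\wedge\omega=\int a\wedge d\phi\wedge\eta$. Up to sign, this is the average of $\oint_\delta a$ over the circles $\delta$ for the probability measure $-\phi'(s)\,ds\,\eta$. Expanding the holonomy to first order gives $|\oint_\delta a|\le|\hol_\delta A-1|+c_M(e')^2$. Restoring the indices, we have shown that
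\begin{equation}\label{eq:flux}
\Big|\int\langle F_A\wedge\lambda_{ij}^A\omega_{ij}\rangle\Big|\le|\lambda_{ij}|\big(d_{ij}+c_M(e'_{ij})^2\big).
\end{equation}

Finally, the bundle is trivial, so $\int_V\langle F_A\wedge F_A\rangle=0$. We also have $\int_V\langle\Psi\wedge\Psi\rangle=-\|\Psi\|_{L^2}^2$, and $\int_V\langle\Omega\wedge\Omega\rangle=M|\lambda|^2$ by \eqref{eq:omega}. Expanding $\Psi=F_A-\Omega$ and applying \eqref{eq:sums}--\eqref{eq:flux} gives
\begin{align*}
\|\Psi\|_{L^2}^2+M|\lambda|^2&=2\int_V\langle F_A\wedge\Omega\rangle
\le 2|\lambda|(\Phi+c_0E)+c_ME^3\\
&\le 2E\Phi+4c_0^2|\lambda|^2+\tfrac14E^2+c_ME^3 .
\end{align*}
Choose $M\ge1+4c_0^2$, and then take $\epsilon$ small enough for the steps above and for $c_M\epsilon\le\frac14$. We obtain $E^2\le2E\Phi+\frac12E^2$, so $E\le4\Phi$.
\end{proof}

We fix these values of $M$ and $\epsilon$ from now on. Let $\mathcal B(V)$ be the space of connections on the trivial bundle, modulo the $L^6_2$ gauge transformations that equal $1$ at $p$. These act freely, so $\mathcal B(V)$ is a Banach manifold, and it carries a residual action of $G$ (see \cite[Chapters 4 and 5]{DK}).

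\begin{Lem}\label{lem:compact}
The solutions of \eqref{eq:main} with $E\le\epsilon$ form a compact subset of $\mathcal B(V)\times\Lambda$.
\end{Lem}

\begin{proof}
Since $G$ is compact, we may work modulo all gauge transformations. Along a sequence $(A_\nu,\lambda_\nu)$ of such solutions, $F^+_{A_\nu}$ is uniformly bounded and $\|F_{A_\nu}\|_{L^2}\le\epsilon_0$. By Lemma \ref{lem:local}(a), the curvatures are bounded in $L^6$. We apply Uhlenbeck's weak compactness theorem and the local slice theorem \cite[Theorems A and F]{Wehrheim}. After changing gauge and passing to a subsequence, $A_\nu=A+a_\nu$, where $d_A^*a_\nu=0$ and $a_\nu\to0$ weakly in $L^6_1$, hence in $C^0$. We may also assume that $\lambda_\nu$ converges. Then
\[ d_A^+a_\nu=\Omega(A_\nu,\lambda_\nu)^+-F_A^+-(a_\nu\wedge a_\nu)^+ \]
converges in $L^6$. By the elliptic estimate, $a_\nu$ converges in $L^6_1$.
\end{proof}

\subsection{Extending representations}

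Because $\epsilon$ does not depend on $N$, we can now choose $N$ to suit the family.

\begin{Lem}\label{lem:path}
For all large $N$ there is a smooth equivariant map $f:K\times[0,1]\to\SU(2)^{gN}$ such that $\Phi\circ f<\epsilon/8$ and
\[ f(k,0)=(1,\dots,1),\qquad f(k,1)=(\rho_k(x_1),\dots,\rho_k(x_g),1,\dots,1). \]
\end{Lem}

\begin{proof}
The relators define an equivariant map $r:\SU(2)^g\to\SU(2)^g$. On each homotopy group it acts by the matrix of exponent sums, which is invertible over $\Z$ because $\Gamma$ is perfect. So $r$ is a homotopy equivalence. The induced self-map of the bundle $K\times_G\SU(2)^g$ over $Z$ is then a fibre homotopy equivalence \cite{Dold}. Hence $r$ induces a homotopy equivalence of the space $\mathcal S$ of continuous equivariant maps $K\to\SU(2)^g$.

The family is a point $\rho\in\mathcal S$ with $r(\rho)=r(1)=1$. Since $r$ is injective on $\pi_0(\mathcal S)$ and surjective on $\pi_1(\mathcal S,1)$, there is a path $x_t$ from $1$ to $\rho$ for which the loop $r(x_t)$ is null-homotopic. Choose $y_{t,v}\in\mathcal S$, for $t,v\in[0,1]$, with
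\[ y_{t,0}=r(x_t),\qquad y_{t,1}=y_{0,v}=y_{1,v}=1 . \]
Replace $y$ by its piecewise geodesic interpolation in $v$ on a fine subdivision. This preserves equivariance and the boundary conditions, and makes each coordinate of $y_{t,v}(k)$ Lipschitz in $v$ with a uniform constant $L$.

Let $f(k,t)$ consist of $x_t(k)$ and the points $y_{t,j/N}(k)$ for $1\le j\le N-1$. Then $(\Phi\circ f)^2\le gL^2/N$. Take $N$ large, and approximate $f$ by a smooth equivariant map with the same values at $t=0,1$.
\end{proof}

We also need the mod 2 Euler class of a Fredholm section (see \cite{Smale}, and \cite{Brussee} for the oriented version). Let $\fs$ be a smooth Fredholm section of index $d$ of a Banach bundle, with compact zero set $S$. Assume that the base is separable and has smooth bump functions. This holds below, because the sixth power of the $L^6_1$ norm is smooth. For any neighborhood $U$ of $S$, the zeros of a small generic perturbation of $\fs$ form a closed $d$-manifold in $U$, and so define a class $[\fs]\in H_d(U;\F_2)$. This class is invariant under homotopies whose total zero set is compact, and is additive when $S$ is a disjoint union of closed sets. If $S$ is a manifold with tangent bundle $\ker D\fs$, then $[\fs]$ is Poincar\'e dual in $S$ to the top Stiefel--Whitney class of $\operatorname{coker}D\fs$.

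\begin{proof}[Proof of Theorem \ref{thm:ext}]
Choose $N$ and $f$ as in Lemma \ref{lem:path}, and let $C$ be the corresponding handlebody. Put
\[ \mathcal X=\prod_{m=1}^l\big(\mathcal B(V_m)\times\Lambda\big). \]
Since $G$ acts freely on $K$, the quotient $(\mathcal X\times K)/G$ is a Banach manifold with a projection $\varpi$ to $Z$. Let $\mathcal N$ be the open subset of $(\mathcal X\times K)/G\times[0,1]$ where, for every $m$, we have $E(A_m,\lambda_m)<\epsilon$ and each coordinate of $h(A_m)f(k,t)^{-1}$ has positive real part. The expressions
\[ F_{A_m}^+-\Omega(A_m,\lambda_m)^+,\qquad\Imag\big(h(A_m)f(k,t)^{-1}\big)\qquad(1\le m\le l) \]
define a smooth section $\fs$ of a Banach bundle over $\mathcal N$. Its zeros are the tuples of solutions of \eqref{eq:main} with $E<\epsilon$ and $h(A_m)=f(k,t)$. By Proposition \ref{prop:energy} these all have $E\le\epsilon/2$. So the zero set is compact by Lemma \ref{lem:compact}.

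Let $\fs_t$ be the restriction of $\fs$ to time $t$. On $\mathcal B(V_m)$, the linearization of $F_A^+$ is Fredholm of index $-3b^+(V_m)$. The term $\Omega$ changes it by a compact operator, and the $3gN$ new variables are balanced by $3gN$ new equations. Thus $\fs_t$ is Fredholm of index $\dim Z-3b$, and
\[ \varpi_*[\fs_0]=\varpi_*[\fs_1]\in H_{\dim Z-3b}(Z;\F_2). \]
At $t=0$ and $t=1$ we have $\Phi\circ f=0$. So at both ends, Proposition \ref{prop:energy} shows that every zero has all $\lambda_m=0$ and all $A_m$ flat.

\textbf{The end $t=0$.} Here the equations do not involve $k$. They come from an equivariant section $\fs'$ of index $-3b$ over an open subset of $\mathcal X$. Its compact zero set $S'$ contains the point $\theta$ at which every connection is trivial.

The derivative of $\fs'$ at $\theta$ is $\bigoplus_mD_m\otimes\su(2)$, where $G$ acts only on $\su(2)$. The operator $D_m$ has index $-b^+(V_m)$. It sends a real 1-form $\alpha$, taken modulo exact forms, and a vector $\ell\in\R^{gN}$ to the form $d^+\alpha-\sum\ell_{ij}\omega_{ij}^+$ together with the periods of $\alpha$, up to sign, on the loops defining $h$.

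We claim that $D_m$ is injective. If $D_m(\alpha,\ell)=0$, then for each $\kappa\in\R$ the abelian pair $(d+\kappa\qi\alpha,\ \kappa\qi\ell)$ solves \eqref{eq:main} exactly and has $h=(1,\dots,1)$. For small $\kappa$, Proposition \ref{prop:energy} gives $E=0$. Thus $\ell=0$ and $d\alpha=0$, and $\alpha$ is exact because $b_1(V_m)=0$.

It follows that $\theta$ is isolated in $S'$, and that the cokernel there is the representation $\su(2)^b$. So $\theta$ gives a copy of $Z$ in the zero set of $\fs_0$ with cokernel bundle $\E^{\oplus b}$. Its contribution to $\varpi_*[\fs_0]$ is $w_3^b\cap[Z]$.

At any other point of $S'$, some $A_m$ is flat and nontrivial. Its holonomy group is nonabelian because $H_1(V_m;\Z)=0$. So $G$ acts freely near the compact set $S'\setminus\{\theta\}$. On the quotient by $G$ the section has index $-3b-3<0$, and a small perturbation removes its zeros. Pulling this perturbation back shows that these points contribute nothing. Therefore
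\begin{equation}\label{eq:class}
\varpi_*[\fs_1]=\varpi_*[\fs_0]=w_3^b\cap[Z].
\end{equation}

\textbf{The end $t=1$.} A zero of $\fs_1$ gives representations of all the groups $\pi_1(V_m)$ that restrict to the same $\rho_k$ on $\Gamma$. That is, it gives an extension of $\rho_k$ to $\Pi$. Write each of the $n$ given elements of $\Pi$ as a product of based loops in the $V_m$. The corresponding products of holonomies are continuous equivariant maps $\mathcal X\to\SU(2)$, and their imaginary parts form a section of $\varpi^*\E^{\oplus n}$.

If the theorem fails, this section is nonzero at every zero of $\fs_1$. Then $\varpi^*w_3^n$ vanishes on a neighborhood of those zeros, and \eqref{eq:class} gives
\[ 0=\varpi_*\big(\varpi^*w_3^n\cap[\fs_1]\big)=w_3^{\,b+n}\cap[Z]. \]
By Poincar\'e duality, this contradicts $w_3^{\,b+n}\neq0$.
\end{proof}

\section{Families of representations}

We now need balanced presentations of perfect groups with families of large height. We build them inside the gauge group of $K$, out of copies of the trefoil group. Topological arguments with unitary representations have been used before to show that quotients of a group are nontrivial, notably by Gerstenhaber and Rothaus \cite{GR} and by Howie \cite{Howie}.

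\subsection{A path of trefoil representations}

\begin{Ex}\label{ex:trefoil}
We recall the usual picture of the representations of the trefoil group $\langle a,b\mid aba=bab\rangle$. For real $\psi$ and $\varphi$, put
\[ \alpha=e^{\qi\psi},\qquad\beta=\cos\psi+\sin\psi\,(\qi\cos\varphi+\qj\sin\varphi). \]
The relation $\alpha\beta\alpha=\beta\alpha\beta$ holds when $\varphi=0$. It also holds when $\sin\psi\cos(\varphi/2)=\frac12$. Indeed, in that case $\Real(\alpha\beta)=\frac12$ and
\[ \Real(\alpha\beta\alpha)=2\Real(\alpha)\Real(\alpha\beta)-\Real(\beta)=0. \]
So $(\alpha\beta)^3=-1=(\alpha\beta\alpha)^2$, and we may cancel $\alpha\beta\alpha$.

Follow the first branch from $(\psi,\varphi)=(0,0)$ to $(\frac\pi6,0)$, and then the second to $(\frac\pi4,\frac\pi2)$. Parametrize the route so that it is stationary near the corner. This gives a smooth path of representations $(\alpha(t),\beta(t))$, $0\le t\le1$, with $\alpha(t)=e^{\qi\psi(t)}$, $\psi(0)=0$, and
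\[ \alpha(0)=\beta(0)=1,\qquad\alpha(1)=\frac{1+\qi}{\sqrt2},\qquad\beta(1)=\frac{1+\qj}{\sqrt2}. \]
For $\vartheta\in\R$, put $\beta_\vartheta(t)=e^{\qi\vartheta}\beta(t)e^{-\qi\vartheta}$. Since $e^{\qi\vartheta}$ commutes with $\alpha(t)$, the pair $(\alpha(t),\beta_\vartheta(t))$ satisfies the trefoil relation too.
\end{Ex}

\begin{Lem}\label{lem:chart}
Let $(\sigma_1,\sigma_2,\sigma_3)=(0,\frac\pi4,\frac\pi2)$. The map
\[ (v_1,v_2,v_3)\longmapsto\prod_{m=1}^3\beta_{\sigma_m+v_m}(1)\,\beta_{\sigma_m}(1)^{-1} \]
is a diffeomorphism from a neighborhood of $0\in\R^3$ to a neighborhood of $1\in\SU(2)$.
\end{Lem}

\begin{proof}
We have $\beta(1)\,\qi\,\beta(1)^{-1}=-\qk$. So the $m$th partial derivative at $0$ is $e^{\qi\sigma_m}(\qi+\qk)e^{-\qi\sigma_m}$. These three vectors are $\qi+\qk$, $\qi-\qj$ and $\qi-\qk$, which form a basis of $\su(2)$.
\end{proof}

\subsection{Perfect groups}

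\begin{Prop}\label{prop:family}
For every principal $G$-bundle $K\to Z$ over a closed manifold, there is a perfect group with a balanced presentation and a family of representations over $K$, none of which is trivial.
\end{Prop}

\begin{proof}
Let $\mathcal H$ be the group of smooth equivariant maps $K\to\SU(2)$, that is, of smooth sections of $K\times_G\SU(2)$. A family over $K$ is the same as a homomorphism to $\mathcal H$.

Cover $Z$ by finitely many open sets $U_j$, each with a fixed trivialization of $K$. Choose smooth functions $\phi_j:Z\to[0,1]$, compactly supported in $U_j$, such that the interiors $U_j'$ of the sets $\{\phi_j=1\}$ cover $Z$. For each smooth function $\vartheta:Z\to\R$, define elements of $\mathcal H$ by
\[ a_j=\alpha(\phi_j),\qquad b_{j,\vartheta}=\beta_\vartheta(\phi_j) \]
in the trivialization over $U_j$, and by $1$ elsewhere. By Example \ref{ex:trefoil},
\begin{equation}\label{eq:braid}
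a_j\,b_{j,\vartheta}\,a_j=b_{j,\vartheta}\,a_j\,b_{j,\vartheta}.
\end{equation}

Let $\mathcal H'\subset\mathcal H$ be the subgroup generated by all the elements $b_{j,\vartheta}\,b_{j,\vartheta'}^{-1}$. We claim that it contains every $a_i$.

First suppose that $\zeta\in\mathcal H$ is uniformly close to $1$, and equals $1$ outside a compact subset of some $U_j'$. Lemma \ref{lem:chart} gives smooth functions $v_1,v_2,v_3$, compactly supported in $U_j'$, such that
\[ \zeta=\prod_{m=1}^3b_{j,\sigma_m+v_m}\,b_{j,\sigma_m}^{-1} \]
on $U_j'$. Outside $U_j'$ both sides equal $1$, so $\zeta\in\mathcal H'$. Now $a_i=\exp(\upsilon)$, where $\upsilon=\qi\,\psi(\phi_i)$ is a smooth section of $\E$. Let $\{\chi_j\}$ be a partition of unity subordinate to $\{U_j'\}$. For every positive integer $R$,
\[ a_i=\prod_j\exp(\chi_j\upsilon/R)^R, \]
since the factors commute. For large $R$, each $\exp(\chi_j\upsilon/R)$ is of the kind just considered. This proves the claim.

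Choose an expression of each $a_i$ as a product of elements $b_{j,\vartheta}\,b_{j,\vartheta'}^{-1}$. Let $\Gamma$ have one generator for each $a_j$, and one for each of the finitely many $b_{j,\vartheta}$ that occur. Impose the relation \eqref{eq:braid} for each of those $b_{j,\vartheta}$, and the chosen expression for each $a_i$. This presentation is balanced, and it comes with a homomorphism $\Gamma\to\mathcal H$.

In the abelianization of $\Gamma$, the relations \eqref{eq:braid} give $b_{j,\vartheta}=a_j$. The remaining relations then kill every $a_i$, so $\Gamma$ is perfect. Finally, every point of $Z$ lies in some $U_j'$, where $a_j$ is conjugate to $\alpha(1)\neq1$. So no representation in the family is trivial.
\end{proof}

\begin{Cor}\label{cor:height}
For every $q$ there is a perfect group with a balanced presentation and a family of representations of height at least $q$.
\end{Cor}

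\begin{proof}
Let $Z=\mathbb{RP}^{2q}\times\mathbb{RP}^{2q}$, and let $L_1,L_2$ be the tautological line bundles of the two factors, with first Stiefel--Whitney classes $z_1,z_2$. The bundle $\E=L_1\oplus L_2\oplus(L_1\otimes L_2)$ is orientable and has $w_3=z_1z_2(z_1+z_2)$. The monomial $z_1^{2q}z_2^q$ occurs in $w_3^q$ with coefficient $1$, so $w_3^q\neq0$. Apply Proposition \ref{prop:family} to the oriented orthonormal frame bundle of $\E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
Take $\Gamma$ as in Corollary \ref{cor:height} with $q=n$, and suppose that $\gamma_1,\dots,\gamma_n$ normally generate it. The maps $k\mapsto\Imag\rho_k(\gamma_i)$ form a section of $\E^{\oplus n}$, which has a zero because $w_3^n\neq0$. At a zero, $\rho_k$ sends every $\gamma_i$, and hence all of $\Gamma$, into $\{\pm1\}$. As $\Gamma$ is perfect, $\rho_k$ is trivial, a contradiction.
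\end{proof}

\section{The Proof}

\subsection{Hyperbolic boundaries}

\begin{Lem}\label{lem:hyp}
Let $C_1$ be a compact connected oriented 4-manifold whose boundary is a homology sphere. Then there are manifolds $C'$, each obtained from $C_1$ by attaching a 1-handle and a 2-handle, such that $C_1\subset C'$ is a homotopy equivalence and $\partial C'$ is a hyperbolic homology sphere homology cobordant to $\partial C_1$. The boundaries $\partial C'$ represent infinitely many diffeomorphism types.
\end{Lem}

\begin{proof}
After attaching a 1-handle, the boundary is $\partial C_1\#(S^1\times S^2)$. Myers \cite{Myers} showed that every knot in a closed connected orientable 3-manifold is homotopic to one with hyperbolic complement. Apply this to $S^1\times\{\mathrm{pt}\}$, and attach a 2-handle along the resulting knot.

For any framing, the two handles cancel up to homotopy. So the cobordism from $\partial C_1$ to $\partial C'$ deformation retracts to $\partial C_1$, and by duality it is a homology cobordism. By Thurston's hyperbolic Dehn surgery theorem \cite{Thurston}, $\partial C'$ is hyperbolic for all large framings. Its volume is strictly less than the volume of the knot complement, and tends to that volume as the framing grows. Hence infinitely many volumes occur.
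\end{proof}

\subsection{The fundamental group criterion}

As in \cite{McD}, we glue both sides of a hypothetical embedding to a third manifold and study the resulting pushout of fundamental groups.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $D$ be a 4-manifold with boundary $\Sigma$ built from one 0-handle and some 2-handles, taking $D=B^4$ if $\Sigma=S^3$. Put $q=6n+2b_2(D)$. Choose $\Gamma$ with a family of height at least $q$ by Corollary \ref{cor:height}, and let $C$ be the homology ball given by Theorem \ref{thm:ext}.

Apply Lemma \ref{lem:hyp} to $C\natural D$, and let $Y=\partial C'$ be any of the resulting hyperbolic manifolds. It is homology cobordant to $\partial C\#\Sigma$, and so to $\Sigma$. If $\Sigma=S^3$, then $C'$ is a homology ball, and $Y$ embeds in its double, which is a homology 4-sphere. In every case $b_2(C')=b_2(D)$, and the inclusion $C\subset C'$ identifies $\pi_1(C')$ with $\Gamma$. The map $\pi_1(Y)\to\pi_1(C')$ is onto, since $C'$ has no handles of index above $2$.

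Suppose that $X=X_1\cup_YX_2$ has $b_2(X)\le n$ and $\wt(\pi_1(X))\le n$. By Mayer--Vietoris, $H_1(X)=H_1(X_1)\oplus H_1(X_2)$, so each summand is generated by $n$ elements. Surger $n$ loops in the interior of each $X_m$ to obtain $X_m'$ with $H_1(X_m';\Z)=0$, and put $X'=X_1'\cup_YX_2'$. Then $\pi_1(X')$ is a quotient of $\pi_1(X)$. Each surgery raises the Euler characteristic by $2$, so
\[ b_2(X_1')+b_2(X_2')=b_2(X')=b_2(X)-2b_1(X)+4n\le5n . \]

Let $V_m=C'\cup_YX_m'$ for $m=1,2$, oriented so as to agree with $C'$. (This reverses the orientation of one of the two pieces of $X'$.) These closed manifolds contain $C$, have $H_1(V_m;\Z)=0$, and satisfy
\[ b^+(V_1)+b^+(V_2)\le5n+2b_2(D). \]
By the Seifert--van Kampen theorem, the pushout $\Pi$ of $\pi_1(V_1)$ and $\pi_1(V_2)$ over $\Gamma$ is the fundamental group of the space $X'\cup_YC'$. Since $\pi_1(Y)\to\pi_1(C')$ is onto, $\Pi$ is a quotient of $\pi_1(X')$, and so $\wt(\Pi)\le n$. Therefore
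\[ \wt(\Pi)+b^+(V_1)+b^+(V_2)\le q, \]
which contradicts Corollary \ref{cor:ineq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
We may assume that $X$ is connected. Cap off each boundary component with a simply connected 4-manifold. The result is closed and orientable and has $b_1=0$, so every homology sphere embedded in it separates. Apply Theorem \ref{mainthm} with $\Sigma=S^3$, taking $n$ at least as large as its second Betti number and the weight of its fundamental group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indef}]
Let $C$ be given by Theorem \ref{thm:ext} for a family of height at least $n$, and put $Y=\partial C$. Suppose that $W$ is simply connected with boundary $Y\#\overline Y$, and let $V=W\cup(\overline C\natural C)$. The fundamental group of $\overline C\natural C$ is carried by its boundary, so $V$ is simply connected. Also $b^\pm(V)=b^\pm(W)$. Both $V$ and $\overline V$ contain $C$ with its given orientation. Corollary \ref{cor:ineq} with $l=1$ now gives $b^+(W)>n$ and $b^-(W)>n$.
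\end{proof}

\end{document}
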